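\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amssymb,amsfonts}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\def\C{\mathbb C}
\def\R{\mathbb R}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wM}{\widetilde M}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cro}{cr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Ad}{Ad}
\allowdisplaybreaks[4]

\begin{document}
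\title[$q$-deformed Araki-Woods factors]{On the isomorphism class of $q$-deformed Araki-Woods factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{$q$-commutation relations, free Araki-Woods factors}
\subjclass[2010]{Primary 46L10; Secondary 46L54, 46L36.}

\begin{abstract}
Let $A$ be the analytic generator of a finite-dimensional orthogonal representation $(\CH_\R,U_t)$ and let $T=\Tr\min(A,A^{-1})$. For small $q$, the factor $\Gamma_q(\CH_\R,U_t)''$ is isomorphic to the corresponding free Araki-Woods factor if $q^2T$ is below a universal constant, and it is not if $q^2T$ is above another one. Thus the transition is governed by the modular spectrum, and there are free examples with $q^2\dim(\CH_\R)$ arbitrarily large.
\end{abstract}
\maketitle

\section{Introduction}

Hiai \cite{Hiai} attached a von Neumann algebra $\Gamma_q(\CH_\R,U_t)''$ to each $q\in(-1,1)$ and each orthogonal representation $(U_t)$ of $\R$ on a real Hilbert space $\CH_\R$. These $q$-Araki-Woods algebras include the $q$-Gaussian algebras of Bo\.zejko and Speicher \cite{BS,BKS}, for which $(U_t)$ is trivial, and the free Araki-Woods factors of Shlyakhtenko \cite{Sh97}, for which $q=0$. Their factoriality was proved by Bikram, Mukherjee, Ricard and Wang \cite{BMRW} in dimension at least three, and in dimension two when the parameter $\lambda$ of the rotation is small. Kumar, Skalski and Wasilewski \cite{KSW} settled the remaining case and computed the type.

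The next question is which factors one obtains. For $q=0$ and a non-trivial almost periodic $(U_t)$, the factor depends only on the group generated by the eigenvalues of the analytic generator $A$ \cite{Sh97}. So one first has to decide when the deformation changes the isomorphism class. In infinite dimension non-isomorphism results were obtained in \cite{Ca,DT,DY} (see also \cite{Is}). In finite dimension, Guionnet and Shlyakhtenko \cite{GS} used free monotone transport and estimates of Dabrowski \cite{Dab} to show that the $q$-Gaussian algebras are free group factors when $|q|$ is small in terms of the dimension. Nelson \cite{Ne} extended this to Hiai's factors, with a bound that also depends on $A$. Conjugate variables exist for every $q$ \cite{MS,KSW}, but the isomorphism problem outside the perturbative range is recorded as open in \cite{DY}, even for trivial $(U_t)$.

We locate the transition between the free and the non-free factors, up to universal constants. The relevant quantity is
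\[
T=\Tr\min(A,A^{-1}).
\]
A fixed vector of $(U_t)$ contributes $1$ to $T$, while a rotation block with parameter $\lambda\in(0,1)$ contributes only $2\lambda$. Our main result is the following.\\

\noindent\textbf{Theorem}: There are universal constants $c,C>0$ such that the following holds whenever $2\leq\dim(\CH_\R)<\infty$.
\begin{enumerate}
\item If $|q|\,\|A\|^2\leq c$ and $q^2T\leq c$, then there is a state preserving isomorphism $\Gamma_q(\CH_\R,U_t)''\cong\Gamma_0(\CH_\R,U_t)''$, which restricts to an isomorphism of the underlying $C^*$-algebras.
\item If $|q|\leq c$ and $q^2T\geq C$, then $\Gamma_q(\CH_\R,U_t)''$ is not isomorphic to any almost periodic free Araki-Woods factor.\\
\end{enumerate}

For $m$ copies of the rotation with parameter $\lambda$, the critical multiplicity as $q\to0$ is therefore of order $1/(q^2\lambda)$, with constants independent of $\lambda$. Moving away from the tracial case makes the factor more likely to be free. In particular, there are free examples in dimensions of order $|q|^{-5/2}$, although the $q$-Gaussian factors stop being free in dimensions of order $q^{-2}$. It also follows that the isomorphism class is not determined by $q$, the dimension and the group generated by the eigenvalues (Cor.~\ref{cor}).

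For (1) we write the derivative of the vacuum state in $q$ as the derivative along a vector field, and then integrate. This scheme is classical and goes back to Moser. The difficulty is to choose the vector field, since a sum over a pair of conjugate generators can have size $\sqrt{\Tr A}$ or $\sqrt T$ depending on their order. We explore each pairing by a rule that always selects the cheaper order. The flow is then controlled in a Banach algebra whose norm remembers this order.

For (2) we perturb the generators to a family that satisfies an exact cubic relation, and show that no deformation of a free Araki-Woods factor can move this family, up to unitary conjugacy. The argument follows Popa's deformation/rigidity method \cite{Po}. It also uses the compactness of left-right commutators as in \cite{Sh04}, a form of Herz's majorization principle \cite{Herz}, and the irreducibility of the centralizer proved in \cite{BMRW}.

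In \S\ref{prelim} we recall the Wick calculus and introduce our norms. The technical work is in \S\ref{tech}, where \S\ref{small} treats small $q^2T$ and \S\ref{large} treats large $q^2T$. Statement (1) is proved in \S\ref{iso} and statement (2) in \S\ref{noniso}.

\section{Preliminaries}\label{prelim}

Throughout, $\CH_\R$ is finite-dimensional and $|q|\leq1/2$. Inner products are linear in the second variable. The letter $K$ denotes a universal constant which may change from line to line, and the constants in $O(\cdot)$ are universal.

\subsection{Hiai's construction}
Let $\CH$ be the complexification of $\CH_\R$ with the inner product $\langle\xi,\eta\rangle_U=\langle\frac2{1+A^{-1}}\xi,\eta\rangle$. Write $\langle\cdot,\cdot\rangle_0$ and $|\cdot|$ for the usual inner product and norm on $\CH^{\otimes n}$. The $q$-Fock space $\CF_q$ is the completion of $\bigoplus_n\CH^{\otimes n}$ for the inner products $\langle\xi,P^{(n)}\eta\rangle_0$, where $P^{(n)}=\sum_{\sigma\in S_n}q^{\inv(\sigma)}\sigma$. Let $\Omega$ be the vacuum vector, $\mathsf N$ the number operator and $c_q(\xi)$ the left creation operators.

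Choose an orthogonal basis $(e_a)_{a\in\CL}$ of $\CH$ and an involution $a\mapsto\bar a$ of the set of \emph{letters} $\CL$ such that
\[
\overline{e_a}=e_{\bar a},\qquad Ae_a=\mu_a^{-1}e_a,\qquad |e_a|^2=\omega_{\bar a},\quad\text{where }\omega_a=\min(1,\mu_a).
\]
Then $\mu_a=\omega_a/\omega_{\bar a}$ and $T=\sum_a\omega_a\omega_{\bar a}$. Put $\Lambda=\|A\|=\max_a\mu_a$. The operators $X_a=c_q(e_a)+c_q(e_{\bar a})^*$ generate the $C^*$-algebra $\Gamma_q(\CH_\R,U_t)$ and the von Neumann algebra $M_q=\Gamma_q(\CH_\R,U_t)''$. The vacuum state $\varphi=\varphi_q$ is faithful on $M_q$, and
\begin{equation}\label{kms}
X_a^*=X_{\bar a},\qquad\varphi(X_aX_{\bar a})=\omega_a,\qquad\varphi(X_aQ)=\mu_a\varphi(QX_a)\quad(Q\in M_q).
\end{equation}
For a word $u=u_1\cdots u_n$ put $e_u=e_{u_1}\otimes\cdots\otimes e_{u_n}$, $X_u=X_{u_1}\cdots X_{u_n}$ and $u^*=\bar u_n\cdots\bar u_1$. The Wick product $W(\xi)=W_q(\xi)$ is the unique noncommutative polynomial in the $X_a$ with $W(\xi)\Omega=\xi$. We have $W(\xi)^*=W(\xi^*)$, where $*$ is the antilinear map with $e_u^*=e_{u^*}$.

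\subsection{Wick formulas}
Let $\pi$ be a partial pairing of $\{1,\dots,n\}$. We call its pairs \emph{arcs}. Let $\cro(\pi)$ be its number of crossings, and let $\iota(\pi)$ be $\cro(\pi)$ plus the number of pairs formed by an arc and an unpaired point under it. Put $\omega_\pi(u)=\prod_{\{i<j\}\in\pi}\delta_{\bar u_i,u_j}\omega_{u_i}$, and let $\pi[e_u]$ be $\omega_\pi(u)$ times the tensor of the unpaired letters. The product formula (see \cite{EP}) reads
\begin{equation}\label{prod}
W(\xi_1)\cdots W(\xi_r)=\sum_\pi q^{\iota(\pi)}\,W\big(\pi[\xi_1\otimes\cdots\otimes\xi_r]\big),
\end{equation}
where no arc of $\pi$ has both ends in the same factor. For $r\leq3$ these pairings satisfy
\begin{equation}\label{count}
\sum_{|\pi|=j}2^{-\iota(\pi)}\leq K3^j.
\end{equation}
Indeed, for $r=2$ the exponent counts the inversions of two shuffles and of an element of $S_j$, which gives the bound $K2^j$. Applying this twice gives $K(j+1)2^j$ for $r=3$.

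Let $\kappa(F)$ be $\iota(F)$ plus twice the number of nested pairs of arcs of $F$. Iterating the identity $W(e_a\otimes\xi)=X_aW(\xi)-W(c_q(e_{\bar a})^*\xi)$ gives
\begin{equation}\label{inverse}
W(e_u)=\sum_F(-1)^{|F|}q^{\kappa(F)}\omega_F(u)\,X_{u\setminus F},
\end{equation}
where $F$ runs over all partial pairings and $u\setminus F$ is the word of unpaired letters. Formulas of this kind, and of the kind in $(ii)$ below, appear in \cite{MS}.

\begin{Lemma}\label{cancel}
$(i)$ Let $J\subseteq\{1,\dots,n\}$ and let $E$ be a pairing of its complement. For $c\in E$, let $j(c)$ be the number of points of $J$ under $c$, and $\nu(c)$ the number of arcs of $E$ nested under $c$. Then, for any scalars $\mathrm w(c)$,
\[
\sum_{F\subseteq E}(-1)^{|F|}q^{\kappa(F)+\cro(E\setminus F)}\prod_{c\in E\setminus F}\mathrm w(c)=q^{\cro(E)}\prod_{c\in E}\big(\mathrm w(c)-q^{j(c)+2\nu(c)}\big).
\]
$(ii)$ For any derivation $\partial$ on the polynomials,
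\[
\partial W(e_u)=\sum_p\sum_F(-1)^{|F|}q^{\kappa(F)}\omega_F(u)\,W(e_{u'})\,\partial(X_{u_p})\,W(e_{u''}).
\]
Here every arc of $F$ passes over $p$, and $u',u''$ are the words of unpaired letters before and after $p$.
\end{Lemma}

\begin{proof}
For $(i)$, note that $\kappa(F)+\cro(E\setminus F)=\cro(E)+\sum_{c\in F}(j(c)+2\nu(c))$.

For $(ii)$, differentiate Eq.~\eqref{inverse} at the position $p$ and expand the monomials on both sides of $p$ by Eq.~\eqref{prod}. The coefficients are given by $(i)$, with $\mathrm w(c)=0$ if $c$ passes over $p$ and $\mathrm w(c)=q^{j(c)}$ otherwise. If some arc does not pass over $p$, then an innermost such arc has $\nu(c)=0$, and the product vanishes.
\end{proof}

\subsection{Atoms}\label{atoms}
Fix a partial pairing $D$ of $\{1,\dots,n\}$ and a letter at each unpaired point. We call the pairs of $D$ \emph{chords}, to tell them from arcs. An \emph{atom} is a tensor $\sum_u\xi(u)e_u$, where $u$ runs over the words with the prescribed unpaired letters and with conjugate letters at the ends of each chord, such that
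\[
|\xi(u)|\leq\prod_{\{i<j\}\in D}\omega_{u_j}.
\]
Thus a chord is weighted by its right letter, and an arc by its left letter. A \emph{rooted atom} is a family $(z_a)_{a\in\CL}$ of atoms with the same chords and a single unpaired point, the \emph{root}, whose letter in $z_a$ is $a$.

Suppose that a chord or an arc carries the letters $a,\bar a$, with $\mu_a<1$. Orient it from $a$ to $\bar a$ if it is a chord, and from $\bar a$ to $a$ if it is an arc. Its weight is then $1$ if it points to the right, and $\omega_a\omega_{\bar a}$ if it points to the left. These orientations agree along a path in which chords and arcs alternate. This gives the following principle, which is trivial when $\mu_a=1$.
\begin{enumerate}
\item[(P)] An alternating path has weight at most $1$. It has weight at most $\omega_a\omega_{\bar a}$ if it is closed, or if it ends to the left of its starting point.
\end{enumerate}

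\begin{Lemma}\label{contract}
Let $\xi$ be an atom and $\pi$ a partial pairing. Suppose that the chords of $\xi$ and the arcs of $\pi$ form $L$ cycles. Then $\pi[\xi]$ is $T^L$ times an atom, which has one chord for each maximal path that begins and ends with a chord.
\end{Lemma}

\begin{proof}
By (P), the sum over the letters of a cycle is at most $T$, and a path from chord to chord has at most the weight of a chord with the same ends. The other paths start at an unpaired point of $\xi$. Their letters are prescribed and their weights are at most $1$.
\end{proof}

Fix $\Theta\geq\max(1,\sqrt T)$. For $\xi\in\CH^{\otimes n}$, let $\|\xi\|$ be the infimum of $\sum_i|t_i|\Theta^{k_i}$ over the decompositions $\xi=\sum_it_i\xi_i$ in which $\xi_i$ is an atom with $k_i$ chords. The map $*$ is isometric for this norm. Let $\CA_\rho$ be the Banach space of series $\sum_n\xi_n$, $\xi_n\in\CH^{\otimes n}$, with norm $\sum_n\rho^n\|\xi_n\|$. Define the product $\star_q$ by $W(\xi\star_q\eta)=W(\xi)W(\eta)$. The second part of the next lemma is in the spirit of \cite{B99,Nou}.

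\begin{Lemma}\label{algebra}
$(i)$ For $\rho\geq4$, the product $\star_q$ has norm at most $K$ on $\CA_\rho$. For $|q|\leq1/4$, so have its first two derivatives in $q$.

$(ii)$ For $\xi\in\CH^{\otimes n}$ we have $\|W(\xi)\|\leq3^n\|\xi\|$.
\end{Lemma}

\begin{proof}
$(i)$. In a product of two atoms each cycle contains at least two chords, and $T\leq\Theta^2$. By Lemma \ref{contract} and Eq.~\eqref{count}, the norm is at most $K\sum_j3^j\rho^{-2j}$. This holds for complex $|q|\leq1/2$, so Cauchy's estimates apply.

$(ii)$. Let $\xi$ be an atom with $k$ chords. By the Wick formula \cite{B99,Nou}, $W(\xi)$ is a sum of $2^n$ normally ordered terms, one for each choice of the set of created positions. Each term carries a factor $q$ for every annihilated position preceding a created one.

The row $(c_q(e_a)/|e_a|)_a$ has norm at most $(1-|q|)^{-1/2}\leq\sqrt2$. So the norm of a term is at most $2^{n/2}$ times that of the scalar matrix $\big[\xi(u)|e_{u'}||e_{u''}^*|\big]_{u',u''}$, where $u'$ and $u''$ are the created and annihilated subwords of $u$. This matrix is dominated entrywise by a tensor product, with one factor for each chord and each unpaired point. A chord whose ends are both created or both annihilated gives a vector of norm at most $\sqrt T$. Every other factor is a contraction. Hence $\|W(\xi)\|\leq2^{3n/2}T^{k/2}$.
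\end{proof}

Finally, a permutation $\sigma$ reverses at most $\inv(\sigma)$ chords, so it maps an atom to $\Lambda^{\inv(\sigma)}$ times an atom. Give $\C[S_n]$ the algebra norm $\sum_\sigma|t_\sigma|\Lambda^{\inv(\sigma)}$. For $n=i+j+k$ we have
\begin{equation}\label{shuffle}
P^{(n)}=\big(P^{(i)}\otimes P^{(j)}\otimes P^{(k)}\big)R,
\end{equation}
where $R$ is the sum of $q^{\inv(\sigma)}\sigma$ over the minimal coset representatives. Since $\|R-1\|\leq\prod_{l\geq1}(1-|q\Lambda|^l)^{-2}-1$, we get $\|R^{\pm1}\|\leq2$ when $|q|\Lambda$ is small. By induction, $\|(P^{(n)})^{\pm1}\|\leq2^n$.

\section{Technical Analysis}\label{tech}

\subsection{The case of small $q^2T$}\label{small}
In this subsection $\Theta=\max(\sqrt T,\Lambda^2)$, and $\delta=|q|\Theta$ is smaller than a suitable universal constant. For a family $V=(V_a)$ of formal series of tensors, let $\partial_V$ be the derivation with $\partial_VX_a=W(V_a)$. If $Q$ is a polynomial, then $\varphi(\partial_VQ)$ involves only finitely many components of $V$.

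\begin{Lemma}\label{field}
There is a family $V=\sum_{k\geq1}V^{(k)}$ with $V_a^*=V_{\bar a}$ such that
\begin{equation}\label{transport}
\frac d{dq}\varphi_q(Q)=\varphi_q(\partial_VQ)\quad\text{for every polynomial }Q.
\end{equation}
Each $V^{(k)}$ is continuous in $q$, and is a combination of rooted atoms with $k$ chords whose coefficients have total modulus at most $K\Lambda^4(K|q|)^{k-1}$. Moreover, $V$ is given by one formula for all representations, in which the letters enter the coefficients only through the numbers $\mu_a$.
\end{Lemma}

\begin{proof}
A \emph{marking} of a pairing $\pi$ consists of two crossing arcs and one of their four ends. By Eq.~\eqref{prod},
\begin{equation}\label{marked}
\frac d{dq}\varphi_q(X_u)=\frac14\sum_{\text{marked pairings }\pi}q^{\cro(\pi)-1}\omega_\pi(u).
\end{equation}

\emph{Step 1: exploring a marked pairing.} Place the positions of $u$ on a circle. Start with the set $D$ of the two marked arcs and with the marked end $p$. The points of $D$ cut the circle into gaps. A \emph{leaf} is an arc of $\pi\setminus D$ with one end $l$ in the gap before $p$ and the other end $r$ in the gap after $p$. If there is no leaf, stop. Otherwise, add to $D$ the leaf for which $l$ is farthest from $p$. Move $p$ to $l$ if $\mu_{u_l}\leq1$, leave it in place if $\mu_{u_l}>1$, and repeat.

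At each step the gap before $p$ is replaced by a part of itself. Hence the rule has the following effect.
\begin{enumerate}
\item[(O)] If the circle is read from the final point $p$, then the first letter $b$ of every added arc satisfies $\mu_b\leq1$.
\end{enumerate}

The \emph{history} of an exploration with $n$ steps records at which steps $p$ moved. It determines the cyclic pattern of $D$, $p$ and the marking. Each step forbids the remaining arcs to join the gap before $l$ to either of the two gaps after the old point $p$. We claim that, at every stage,
\begin{enumerate}
\item[(a)] an arc with at most one point of $D$ on one of its sides is not forbidden;
\item[(b)] any other arc is forbidden or crosses at least two arcs of $D$.
\end{enumerate}
Both hold initially. A newly forbidden arc has at least two points of $D$ on each side, so (a) persists. For (b), let $c$ have at least two points of the new $D$ on each side. If it has at least two old points on each side, use induction. Otherwise one side contains exactly one old point and at least one of $l,r$. If it contains just one of $l,r$, then $c$ crosses two arcs. If it contains both, then the old point is $p$ and $c$ is forbidden. This proves the claim.

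Stopping also forbids the leaves at the final point $p$. By (a), an arc added at some step is never forbidden by an earlier step. Therefore a copy $D\subseteq\pi$ of the pattern of a given history is the outcome of the exploration exactly when its letters obey the history and no arc of $\pi\setminus D$ is forbidden.

\emph{Step 2: the Wick coefficients.} Sort the terms of Eq.~\eqref{marked} by the final point $p$, and write $u=u'au''$ with $a$ at that point. Rotating the word to $au''u'$ divides $\omega_\pi$ by $\prod_i\mu_{u'_i}$. By Eq.~\eqref{kms}, the same factor relates $\varphi(X_{u'}W(V_a)X_{u''})$ to $\varphi(W(V_a)X_{u''u'})$. So it suffices to achieve $\varphi(W(V_a)\,\cdot\,)=\phi_a$, where $\phi_a(X_u)$ is the sum of those terms of Eq.~\eqref{marked} for the word $au$ whose exploration stops at the first position. By Step 1,
\[
\phi_a(X_u)=\frac14\sum_{n\geq0}q^n\sum_{\text{histories}}\ \sum_{J,E}\omega_{D\cup E}(au)\,q^{\cro(E)}\prod_{c\in E}\mathrm w(c).
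\]
Here $J$ is the set of the $2n+3$ points of $D$ other than $p$, and $E$ is a pairing of the remaining positions. The letters of $D$ obey the history. The weight $\mathrm w(c)$ is $0$ if $c$ is forbidden, and otherwise it is $q$ raised to the number of arcs of $D$ crossed by $c$.

By (a), (b) and the stopping rule, $\mathrm w(c)=q^{j(c)}$ if $j(c)\leq1$, and $|\mathrm w(c)|\leq q^2$ otherwise. By Eq.~\eqref{inverse} and Lemma \ref{cancel}$(i)$, $\phi_a(W(e_u))$ is given by the same sum with $\mathrm w(c)$ replaced by $\mathrm w(c)-q^{j(c)+2\nu(c)}$. If some arc of $E$ has $j(c)\leq1$, then an innermost such arc makes the product vanish. Hence this product always has modulus at most $(2q^2)^{|E|}$.

\emph{Step 3: the estimate.} With $P=\bigoplus_nP^{(n)}$, the required family is given by
\[
PV_a=\sum_u\phi_a(W(e_u))\,|e_u|^{-2}e_{u^*}.
\]
In a term of this sum, the arc at $p$ gives an unpaired letter $a$ with the factor $1$. Every other arc of $D\cup E$, with first letter $b$, gives a chord with first letter $b$ and with the factor $1/\omega_{\bar b}$. This equals the weight $\omega_{\bar b}$ of the chord if $\mu_b\leq1$, and is at most $\Lambda^2\omega_{\bar b}$ in any case. By (O), the loss $\Lambda^2$ occurs only for the two marked arcs and the arcs of $E$.

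There are $k=n+1+e$ chords, where $e=|E|$. The sum of $2^{-\cro(E)}$ over the pairings of $2e$ points is at most $8^e$, since it is a moment of a $\frac12$-Gaussian variable, whose norm is $\sqrt8$. So the total modulus is at most
\[
\Lambda^4\sum_{n+e=k-1}2^n|q|^n\binom{2k+1}{2e}(16q^2\Lambda^2)^e\leq K\Lambda^4(K|q|)^{k-1},
\]
because $|q|\Lambda^2\leq1$. Applying $P^{-1}$ costs at most $2^{2k+1}$. Finally, replacing $V_a$ by $(V_a+V_{\bar a}^*)/2$ preserves Eq.~\eqref{transport} and the estimate.
\end{proof}

Regard $W_q$ as a linear bijection onto the noncommutative polynomials, and let $\dot W_q$ be its derivative in $q$. Define $G=G_q$ by
\[
W(G\xi)=\dot W(\xi)+\partial_VW(\xi),
\]
and let $G^{m,n}:\CH^{\otimes n}\to\CH^{\otimes m}$ be its blocks.

\begin{Lemma}\label{generator}
The blocks of $G$ are continuous in $q$. There is a constant $C_A$, independent of $q$, such that $\|G^{m,n}\|\leq C_A(n+1)6^{-|m-n|}$ for the norms of \S\ref{atoms}.
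\end{Lemma}

\begin{proof}
A \emph{diagram} is a pairing of a row of inputs and a row of outputs. Its strands are caps (two inputs), cups (two outputs) and through strands. A \emph{diagram operator} is a map between tensor powers whose matrix entries in the bases $(e_u)$ vanish unless caps and cups join conjugate letters and through strands join equal letters. Call it \emph{normalized} if its entries are bounded by the product of the weights of its caps, viewed as arcs, and of its cups, viewed as chords. If $S$ is normalized and has $r$ strands, then
\begin{equation}\label{local}
\|1\otimes S\otimes1\|\leq\Theta^r.
\end{equation}
To see this, argue as in Lemma \ref{contract}. Each cycle costs $T\leq\Theta^2$ and uses up a chord and a cap. Each cup adds a chord. The number of reversed chords is at most the number of through strands, and each of them costs at most $\Lambda\leq\Theta$.

Expand $\partial_VW(e_u)$ by Lemma \ref{cancel}$(ii)$ and Eq.~\eqref{prod}. A term is specified by the position $p$, the pairing $F$, a rooted atom of some $V^{(k)}$, and a pairing $\pi$ of the three factors. It is a scalar multiple of $1\otimes S\otimes1$, where $S$ acts on the smallest interval containing $p$ and all contracted inputs. By (P), we may take $S$ normalized and the scalar equal to $\pm q^{\kappa(F)+\iota(\pi)}$ times the coefficient of the atom. Each block of $G$ contains finitely many terms, so it is continuous in $q$.

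Write $G=G_1+G_2$, where $G_2$ collects the terms with at least one cap and no cup. It contains all of $W^{-1}\dot W$. It also contains every term in which $\pi$ contracts the whole atom.

Consider a term of $G_1$. The atom accounts for $k+1$ strands of $S$. Any other strand is an arc of $F$, an arc of $\pi$ passing over the atom, or an uncontracted input of the interval. The first passes over $p$, the second passes over an uncontracted letter of the atom, and the third lies under an arc of $F$ or of $\pi$. Hence
\[
r\leq k+1+\iota(F)+\iota(\pi).
\]
Also $|F|\leq\iota(F)$ and $|\pi|\leq2k+1+\iota(\pi)$. For small $\delta$, Eq.~\eqref{count} then gives $\sum_{F,\pi}(144\delta)^{\iota(F)+\iota(\pi)}\leq K^{k+1}$. Consequently, for fixed $n$ and $p$,
\begin{equation}\label{sumterms}
\sum_{\text{terms of }G_1}|\text{scalar}|\,(144\,\Theta)^r\leq K\Lambda^4\Theta^2\sum_{k\geq1}(K\delta)^{k-1}\leq K\Lambda^4\Theta^2.
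\end{equation}
Since $|m-n|\leq2r$, Eq.~\eqref{local} proves the assertion for $G_1$.

The terms of $G_2$ need not be summable in this way, so we recover $G_2$ from $G_1$. Wick products of different degrees are orthogonal for every $q$. Differentiating this fact and using Eq.~\eqref{transport}, we obtain
\[
P^{(m)}G^{m,n}=-(G^{n,m})^*P^{(n)}\qquad(m<n),
\]
with adjoints taken for $\langle\cdot,\cdot\rangle_0$. Both sides are finite sums of diagram operators. By Lemma \ref{field}, the identity holds with the same coefficients for every multiple of $(U_t)$; no convergence is involved here. In a large multiple we can put different pairs $\{a,\bar a\}$ on different strands, so the identity holds for each diagram separately. Permutations do not change the numbers of caps and cups. Therefore
\[
G_2^{m,n}=-(P^{(m)})^{-1}(G_0^{n,m})^*P^{(n)}\qquad(m<n),
\]
where $G_0$ is the part of $G_1$ without caps. The other blocks of $G_2$ vanish.

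If $S$ is normalized and has no caps, then $S^*$ is normalized, because each cup turns into a cap with an extra factor $\omega_b\omega_{\bar b}$. By Eq.~\eqref{shuffle},
\[
(P^{(m)})^{-1}(1\otimes S^*\otimes1)P^{(n)}=R^{-1}\big(1\otimes P^{-1}S^*P\otimes1\big)R',
\]
and this operator has norm at most $4\cdot4^r\Theta^r$. So Eq.~\eqref{sumterms} proves the assertion for $G_2$ as well.
\end{proof}

\subsection{The case of large $q^2T$}\label{large}
In this subsection $\Theta=\sqrt T$, $\rho=4$, and
\[
\eps=|q|+(q^2T)^{-1/2}
\]
is smaller than a suitable universal constant. Nothing is assumed about $\Lambda$. Note that $T^{-1/2}\leq\eps|q|$. We identify $\xi$ with $W(\xi)$.

Define real Banach spaces $\CS$ and $\CV$ in the same way as $\CA_4$, using only atoms with real coefficients. For $\CS$ use the atoms without unpaired points, and for $\CV$ use the rooted atoms. The proof of Lemma \ref{algebra} shows that the products $\CS\times\CS\to\CS$, $\CS\times\CV\to\CV$ and $\CV\times\CS\to\CV$ have norm at most $K$. The generators form an element $X=(X_a)$ of $\CV$. For any family $z$, put $z^*=(z_{\bar a}^*)_a$.

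Let $\CL_-=\{b:\mu_b\leq1\}$ and $T_-=\sum_{b\in\CL_-}\omega_b$, so that $T/2\leq T_-\leq T$. For families $y,z,z'$ set
\[
(y|z)=\frac1{T_-}\sum_{b\in\CL_-}y_bz_{\bar b},\qquad\{y,z,z'\}_a=\frac1{qT_-}\sum_{b\in\CL_-}y_bz_az'_{\bar b}.
\]

\begin{Lemma}\label{triple}
The maps $(\cdot|\cdot):\CV^2\to\CS$ and $\{\cdot,\cdot,\cdot\}:\CV^3\to\CV$ have norm at most $K$. Let $y\in\CV$ and $g\in\CS$ have norm one, and let $y^{(1)}$ be the component of $y$ of degree one. Then, up to errors $O(\eps)$,
\begin{gather*}
(X|X)=1,\qquad(Xg|X)=\varphi(g)1,\\
\{X,X,y\}=X(X|y),\qquad\{X,y,X\}=y^{(1)},\qquad\{y,X,X\}=(y|X)X.
\end{gather*}
\end{Lemma}

\begin{proof}
It suffices to treat atoms. The sum over $b\in\CL_-$ joins the two outer roots by a new chord. Since $\omega_{\bar b}=1$, the resulting tensor is again an atom. Expand by Eq.~\eqref{prod}, estimate each term by Lemma \ref{contract}, and sum with Eq.~\eqref{count}. Every cycle contains at least two chords, unless an arc joins the two outer roots. In that case call $\pi$ \emph{closing}.

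In $(y|z)$, a term has relative size $O(T^{-1/2}|q|^{\iota(\pi)})$ if $\pi$ is not closing, and $O(|q|^{\iota(\pi)})$ if it is. So the map is bounded, and up to $O(\eps)$ only the closing pairings with $\iota(\pi)=0$ contribute. The same applies to $\sum_bX_bgX_{\bar b}$. This gives the first two formulas.

In the triple product, a term which is not closing has relative size $O(\eps|q|^{\iota(\pi)})$. The same bound holds if $\pi$ is closing and contracts the middle root, because the path from that root then uses up a chord. In the remaining terms the middle root lies uncontracted under the closing arc. Then $\iota(\pi)\geq1$, and the relative size is $O(|q|^{\iota(\pi)-1})$. So the map is bounded, and up to $O(\eps)$ only these terms with $\iota(\pi)=1$ contribute.

In $\{X,y,X\}$ this forces $y$ to have degree one, and the term equals $y$. In $\{X,X,y\}$ it forces the root of $y$ to be its first letter, and the term equals $X\otimes g_0$, where $g_0$ is the leading term of $(X|y)$. Moreover $Xg_0=X\otimes g_0+O(\eps)$, since a contraction uses up a chord. The last formula follows by taking adjoints.
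\end{proof}

\begin{Proposition}\label{core}
There are $Z=Z^*\in\CV$ with $Z=X+O(\eps)$ and real numbers $\theta_a=1+O(\eps)$ such that, with $h=(Z|Z)-1$,
\begin{equation}\label{relation}
\theta_aZ_a=\{Z,Z,Z\}_a-\tfrac12(hZ_a+Z_ah)\qquad(a\in\CL).
\end{equation}
\end{Proposition}

\begin{proof}
For $z=z^*\in\CV$, let $\theta_a(z)=\theta_{\bar a}(z)$ be the coefficient of $e_a$ in $z_a$. Put $h(z)=(z|z)-1$ and $g(z)=(X|z)-(z|X)$, and define
\[
\Psi(z)_a=\theta_a(z)z_a-\{z,z,z\}_a+\tfrac12\big(h(z)z_a+z_ah(z)\big)+\tfrac12[z_a,g(z)].
\]
This is a cubic polynomial map of the space $\{z\in\CV:z=z^*\}$ into itself, with universally bounded coefficients. By Lemma \ref{triple}, $\Psi(X)=O(\eps)$. Up to $O(\eps)$, the derivative at $X$ in a unit direction $y$ of the first term is $y+y^{(1)}$. That of the second is $-X(X|y)-y^{(1)}-(y|X)X$, and that of the last two together is $X(X|y)+(y|X)X$. Hence $d\Psi(X)=\mathrm{id}+O(\eps)$. The contraction principle gives $Z=X+O(\eps)$ with $\Psi(Z)=0$.

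It remains to show that $g=g(Z)$ is a scalar. Apply the map $y\mapsto(Z|y)-(y|Z)$ to $\Psi(Z)=0$. It kills the first term because $\theta_a=\theta_{\bar a}$. It kills the second because
\[
\sum_{a,b\in\CL_-}\big(Z_aZ_bZ_{\bar a}Z_{\bar b}-Z_bZ_aZ_{\bar b}Z_{\bar a}\big)=0,
\]
and the third because $h$ commutes with $(Z|Z)$. We are left with
\[
(Z|Z)g+g(Z|Z)-2(Zg|Z)=0.
\]
The same equation holds for $g^\circ=g-\varphi(g)1$. By Lemma \ref{triple}, its left side is then $2g^\circ+O(\eps\|g^\circ\|)$. So $g^\circ=0$.
\end{proof}

We also need estimates in the operator norm.

\begin{Lemma}\label{opnorm}
$(i)$ If $z\in\CV$ has norm one, then $z_a=z_a^++z_a^-$, where $z_a^\pm$ belong to the $C^*$-algebra generated by the left creation operators and
\[
\Big\|\sum_a\omega_{\bar a}^{-1}z_a^+(z_a^+)^*\Big\|\leq K,\qquad\Big\|\sum_a\omega_a^{-1}(z_a^-)^*z_a^-\Big\|\leq K.
\]
In particular, the column $(\omega_a^{1/2}z_a)_{a\in\CL}$ and the row $(z_b)_{b\in\CL_-}$ have norm at most $K\sqrt T$.

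$(ii)$ The matrix $\big[\omega_a^{1/2}(Z_bZ_a-qZ_aZ_b)\big]_{a\in\CL,\,b\in\CL_-}$ has norm $O(\eps|q|T)$.
\end{Lemma}

\begin{proof}
We repeat the proof of Lemma \ref{algebra}$(ii)$ with additional row and column indices. Only the tensor factors attached to the roots change.

$(i)$. Let $z_a^+$ collect the terms of the Wick formula in which the root is created, and $z_a^-$ the others. With the stated weights, the factor attached to the root is an identity matrix. This gives both inequalities. They imply $\|z_a^+\|^2\leq K\omega_{\bar a}$ and $\|z_a^-\|^2\leq K\omega_a$, and the last assertion follows.

$(ii)$. We first show that for $y,z\in\CV$ of norm one,
\begin{equation}\label{transpose}
\big\|\big[\omega_a^{1/2}y_bz_a\big]_{a\in\CL,\,b\in\CL_-}\big\|\leq K|q|T.
\end{equation}
Take atoms, and expand $y_bz_a$ by Eq.~\eqref{prod} and then by the Wick formula. If the two roots are joined by a path, they give a factor of norm at most $1$. Otherwise the contracted atom has two unpaired letters $b$ and $a$. The letter $b$ gives a factor of norm at most $1$ if it is created, and at most $\sqrt T$ if it is annihilated. For $a$ the two bounds are exchanged.

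Since $\sqrt T\leq|q|T$, it remains to consider the terms with $a$ created and $b$ annihilated, for which the bound is $T$. If $b$ precedes $a$, the Wick formula supplies a factor $q$. If $a$ precedes $b$, then one of the roots was contracted. This uses up a chord and saves a factor $T^{-1/2}\leq|q|$. Thus Eq.~\eqref{transpose} holds.

By Eq.~\eqref{transpose} and $(i)$, replacing $Z$ by $X$ changes the matrix in $(ii)$ by $O(\eps|q|T)$. In the normally ordered form of $X_bX_a-qX_aX_b$, the term $c_q(e_a)c_q(e_{\bar b})^*$ cancels. The other terms contribute $O(\sqrt T)=O(\eps|q|T)$.
\end{proof}

\section{Isomorphism}\label{iso}

\begin{Theorem}\label{free}
There is a universal $c>0$ with the following property. If $|q|\,\|A\|^2\leq c$ and $q^2T\leq c$, then there is a $*$-isomorphism $\Gamma_0(\CH_\R,U_t)\to\Gamma_q(\CH_\R,U_t)$ preserving the vacuum states. It extends to an isomorphism $M_0\cong M_q$.
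\end{Theorem}

\begin{proof}
For small $c$, the results of \S\ref{small} apply on the whole interval $I$ between $0$ and the given value of $q$. We now let $q$ vary in $I$. By Lemma \ref{generator}, for $4\leq\rho'<\rho\leq5$ the map $G_q:\CA_\rho\to\CA_{\rho'}$ is continuous in $q$ and has norm at most $C'/(\rho-\rho')$, with $C'$ independent of $q$.

We solve the equation
\begin{equation}\label{ode}
\dot\xi_q=-G_q\xi_q
\end{equation}
by Ovsyannikov's method. Splitting $[\rho',\rho]$ into $k$ equal parts bounds the $k$-th term of the Dyson series by $\big(C'k|q_2-q_1|/(\rho-\rho')\big)^k/k!$. So the series defines a bounded solution operator $\mathcal U(q_2,q_1):\CA_\rho\to\CA_{\rho'}$ when $|q_2-q_1|<(\rho-\rho')/(eC')$. The same estimate shows that solutions which are bounded in some $\CA_\rho$, $\rho>4$, are unique. Take $|q_2-q_1|$ so small that the loss of radius is less than $1/10$.

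For finite tensors $\xi,\eta$, differentiate the identity $W(\xi\star_q\eta)=W(\xi)W(\eta)$ in $q$. Since $\partial_V$ is a derivation, we get
\[
G(\xi\star_q\eta)=G\xi\star_q\eta+\xi\star_qG\eta-\xi\,\dot\star_q\,\eta.
\]
By Lemma \ref{algebra}, this extends to $\CA_\rho$ for $\rho>4$. Hence the product of two solutions of Eq.~\eqref{ode} is a solution. So is the adjoint of a solution, because $V_a^*=V_{\bar a}$. Moreover, Eq.~\eqref{transport} gives
\[
\varphi_q(W_q(G\xi))=\frac d{dq}\varphi_q(W_q(\xi))=0,
\]
so the vacuum component of a solution is constant.

It follows that $W_{q_2}\,\mathcal U(q_2,q_1)W_{q_1}^{-1}$ is a state preserving $*$-homomorphism from $W_{q_1}(\CA_{9/2})$ into $\Gamma_{q_2}(\CH_\R,U_t)$. It is isometric, since $\|x\|=\lim_k\varphi((x^*x)^k)^{1/2k}$ for a faithful state. Its range contains all polynomials, since $\mathcal U(q_2,q_1)\mathcal U(q_1,q_2)\xi=\xi$ for finite tensors $\xi$. So it extends to a state preserving isomorphism of the $C^*$-algebras, and then of their weak closures in the GNS representations. Finitely many such steps cover $I$.
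\end{proof}

\section{Non-isomorphism}\label{noniso}

The set up of \S\ref{large} is in force in this section. Suppose, towards a contradiction, that $M=M_q$ is isomorphic to a free Araki-Woods factor $\Gamma_0(\CK_\R,U'_t)''$ with $(U'_t)$ almost periodic.

We first match the states. That factor is full, and its free quasi-free state $\psi$ has factorial centralizer \cite{Sh97}. Since $\dim(\CH_\R)\geq T\geq5$, the centralizer $M^\varphi$ is a factor by \cite[Thm.~5.1]{BMRW}. On a full factor with separable predual, two almost periodic weights of infinite mass with factorial centralizers are unitarily conjugate up to a scalar \cite[Thm.~4.7 and Lemma~4.8]{Co}. Applying this to $\varphi\otimes\Tr$ and $\psi\otimes\Tr$, we may write
\[
M=p\big(\Gamma_0(\CK_\R,U'_t)''\,\overline\otimes\,\mathbf B(\ell^2)\big)p.
\]
Here $p$ is a projection of finite weight in the centralizer of $\psi\otimes\Tr$, and $\varphi$ is the normalized restriction of this weight. Put
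\[
\wM=p\big(\Gamma_0(\CK_\R\oplus\CK_\R,U'_t\oplus U'_t)''\,\overline\otimes\,\mathbf B(\ell^2)\big)p\supseteq M,
\]
and denote its state by $\varphi$ again. Let $E_M$ be the $\varphi$-preserving conditional expectation onto $M$, and write $\|x\|_\varphi=\varphi(x^*x)^{1/2}$.

Let $\alpha_s$ and $\beta$ be the automorphisms induced by the rotation of $\CK_\R\oplus\CK_\R$ through the angle $s$ and by $1\oplus(-1)$. Then $\beta$ fixes $M$ pointwise and $E_M\beta=E_M$. Let $\CG_s$ be the set of automorphisms $x\mapsto w^*\alpha_s(x)w$ of $\wM$, where $w$ lies in the centralizer of the weight, $w^*w=p$ and $ww^*=\alpha_s(p)$. These sets are non-empty and consist of $\varphi$-preserving maps. They satisfy $\CG_s\CG_{s'}\subseteq\CG_{s+s'}$ and $\CG_s^{-1}=\beta\CG_s\beta=\CG_{-s}$. There are elements of $\CG_s$ converging pointwise to the identity as $s\to0$. By freeness, $L^2(\wM)\ominus L^2(M)$ is a multiple of the coarse $M$-bimodule. For $\gamma\in\CG_{\pi/2}$, the whole of $L^2(\wM)$ is a multiple of the coarse $\gamma(M)$-$M$-bimodule.

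Call $x\in\wM$ a \emph{$\mu$-eigenvector} if $\varphi(xQ)=\mu\varphi(Qx)$ for all $Q\in\wM$. Right multiplication by such an $x$ has norm $\mu^{-1/2}\|x\|$ on $L^2(\wM)$, and $|x|$, $|x^*|$ lie in $\wM^\varphi$. For a family $v=(v_a)$ in which each $v_a$ is a $\mu_a$-eigenvector, put
\[
\|v\|_2^2=\frac1T\sum_a\omega_a\|v_a\|_\varphi^2.
\]
Then $\|v^*\|_2=\|v\|_2$. The family $Z$ of Prop.~\ref{core} is of this kind. Lemma \ref{opnorm} and its adjoint form give, for $\zeta\in\wM^\varphi$,
\begin{gather}
\|Z\zeta\|_2+\|\zeta Z\|_2\leq K\|\zeta\|_\varphi,\qquad\|(Z|v)\|_\varphi+\|(v|Z)\|_\varphi\leq K\|v\|_2,\label{rowcol}\\
\|\{Z,Z,v\}-Z(Z|v)\|_2+\|\{v,Z,Z\}-(v|Z)Z\|_2\leq K\eps\|v\|_2.\label{onesided}
\end{gather}
These estimates, and Eq.~\eqref{poincare} below, remain true when $Z$ is replaced by its image under a $\varphi$-preserving automorphism of $\wM$.

\begin{Lemma}\label{gap}
The map $\Phi(\xi)=(Z\xi|Z)$ on $L^2(\wM)$ is the sum of a compact operator supported on $L^2(M)$ and an operator of norm $O(T^{-1/2})$. Moreover,
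\begin{equation}\label{poincare}
\|\zeta-\varphi(\zeta)1\|_\varphi\leq K\|Z\zeta-\zeta Z\|_2\qquad(\zeta\in\wM^\varphi),
\end{equation}
and $\|\gamma(Z)-Z\|_2\geq1/K$ for every $\gamma\in\CG_{\pi/2}$.
\end{Lemma}

\begin{proof}
For $b\in\CL_-$, let $r_b$ be right multiplication by $Z_{\bar b}$. Then $\sum_b\|r_b\|^2\leq KT$. Let $Z_b^\pm$ act on $L^2(M)=\CF_q$ and on the first leg of each coarse summand. We have
\[
T_-\Phi=\sum_bZ_b^+r_b+\sum_br_bZ_b^-+\sum_b[Z_b^-,r_b].
\]
The first two sums have norm $O(\sqrt T)$ by Lemma \ref{opnorm}$(i)$. The last sum vanishes on the coarse summands. It is compact on $\CF_q$: left and right creation operators commute, and the commutator of a left annihilation operator with a right creation operator is a multiple of $q^{\mathsf N}$.

If $Z$ is replaced by $X$, then $\Phi$ changes by $O(\eps)$, and the last sum becomes $T_-q^{\mathsf N}$ on $\CF_q$. Hence $\|\Phi(\zeta)\|_\varphi\leq K\eps\|\zeta\|_\varphi$ when $\varphi(\zeta)=0$. Since $(Z\zeta-\zeta Z|Z)=\Phi(\zeta)-\zeta(Z|Z)$ and $(Z|Z)=1+O(\eps)$, Eq.~\eqref{poincare} follows from Eq.~\eqref{rowcol}.

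For $\gamma\in\CG_{\pi/2}$, the estimate on coarse bimodules gives $\|(\gamma(Z)|Z)\|_\varphi=O(T^{-1/2})$. So $\|(\gamma(Z)-Z|Z)\|_\varphi\geq1/2$, and Eq.~\eqref{rowcol} gives the last assertion.
\end{proof}

We need the first assertion of Lemma \ref{gap} when the two copies of $Z$ are moved separately. They will be close to $Z$ only in $\|\cdot\|_2$, so vectors with small support need an argument of their own.

\begin{Lemma}\label{herz}
Let $\gamma_n',\gamma_n''$ be $\varphi$-preserving automorphisms of $\wM$ such that $Z'=\gamma_n'(Z)$ and $Z''=\gamma_n''(Z)$ converge to $Z$ in $\|\cdot\|_2$. Let $(\xi_n)$ be a $\|\cdot\|_\varphi$-bounded sequence of $\mu$-eigenvectors with $E_M(\xi_n)=0$. Then
\[
\|(Z'\xi_n|Z'')\|_\varphi\leq KT^{-1/2}\|\xi_n\|_\varphi+o(1).
\]
\end{Lemma}

\begin{proof}
Choose $R_n\to\infty$ with $R_n(\|Z'-Z\|_2+\|Z''-Z\|_2)\to0$. Write $\xi_n=\xi_n^\flat+\xi_n^\sharp$, where $\xi_n^\flat=\xi_n1_{[0,R_n]}(|\xi_n|)$. The left and right supports of $\xi_n^\sharp$ lie in $\wM^\varphi$, and their traces tend to $0$. Hence $\xi_n^\sharp$ and $E_M(\xi_n^\flat)$ tend weakly to $0$ in $L^2(\wM)$.

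By the choice of $R_n$, we have $(Z'\xi_n^\flat|Z'')=\Phi(\xi_n^\flat)+o(1)$. So Lemma \ref{gap} gives the estimate for $\xi_n^\flat$.

Now put $\xi=\xi_n^\sharp$ and $\eta=(Z'\xi|Z'')$. Both are $\mu$-eigenvectors, and so are the partial isometries in the polar decompositions $\xi=w|\xi|$ and $\eta=w'|\eta|$. Set
\[
B_b'=|\eta^*|^{1/2}Z_b'|\xi^*|^{1/2},\qquad B_b''=|\eta|^{1/2}Z_b''|\xi|^{1/2}.
\]
Then $\varphi(\eta^*Z_b'\xi Z''_{\bar b})=\varphi(w'^*B_b'wB_b''^*)$. Summing over $b\in\CL_-$ and using the Cauchy-Schwarz inequality, we get
\[
\|\eta\|_\varphi^4\leq\mu^{-1}\,\varphi\big(|\eta^*|\,\Phi'(|\xi^*|)\big)\;\varphi\big(|\eta|\,\Phi''(|\xi|)\big),
\]
where $\Phi'=\gamma_n'\Phi\gamma_n'^{-1}$ and $\Phi''=\gamma_n''\Phi\gamma_n''^{-1}$. The bounded sequences $\gamma_n'^{-1}(|\xi^*|)$ and $\gamma_n''^{-1}(|\xi|)$ in $L^2(\wM)$ have supports of trace tending to $0$, so they are weakly null. Apply Lemma \ref{gap} to them, and use $\|x^*\|_\varphi^2=\mu\|x\|_\varphi^2$ for $x=\xi,\eta$. This gives $\|\eta\|_\varphi\leq KT^{-1/2}\|\xi\|_\varphi+o(1)$.
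\end{proof}

\begin{Theorem}\label{nonfree}
There are universal $c,C>0$ such that, if $|q|\leq c$ and $q^2T\geq C$, then $M_q$ is not isomorphic to any almost periodic free Araki-Woods factor.
\end{Theorem}

\begin{proof}
Assume the contrary and keep the above notation. Put
\[
d(s)=\inf_{\gamma\in\CG_s}\|\gamma(Z)-Z\|_2.
\]
Then $d$ is subadditive and $d(s)\to0$ as $s\to0$. By Lemma \ref{gap}, $d(\pi/2)>0$. We claim that
\begin{equation}\label{doubling}
d(2s)\leq\tfrac12d(s)\quad\text{for all small }s>0.
\end{equation}
This gives $d(s)\leq2^{-k}d(2^{-k}s)$ for every $k$, so $d$ vanishes near $0$. Then $d(\pi/2)=0$ by subadditivity, which is the desired contradiction.

Suppose that Eq.~\eqref{doubling} fails along a sequence $s_n\to0$. By subadditivity, $d_n=d(s_n)>0$. Choose $\gamma_n'\in\CG_{s_n}$ with $\|\gamma_n'(Z)-Z\|_2\leq2d_n$, and let $\gamma_n''=\beta\gamma_n'\beta\in\CG_{-s_n}$. Put $Z'=\gamma_n'(Z)$, $Z''=\gamma_n''(Z)=\beta(Z')$ and $v=Z'-Z''$. Then $\|v\|_2\leq4d_n$ and $E_M(v_a)=0$ for all $a$. Since $\{Z',v,Z''\}_a=q^{-1}(Z'v_a|Z'')$, Lemma \ref{herz} applied to $v_a/d_n$ shows that, for large $n$,
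\begin{equation}\label{middle}
\|\{Z',v,Z''\}\|_2\leq K\eps d_n.
\end{equation}

Both $Z'$ and $Z''$ satisfy Eq.~\eqref{relation}, with $h'=\gamma_n'(h)$ and $h''=\gamma_n''(h)$ of operator norm $O(\eps)$. We have $h'-h''=(Z'|v)+(v|Z'')$ and
\[
\{Z',Z',Z'\}-\{Z'',Z'',Z''\}=\{Z',Z',v\}+\{Z',v,Z''\}+\{v,Z'',Z''\}.
\]
Subtract the two relations and use Eq.~\eqref{onesided} and Eq.~\eqref{middle}. Up to an error $O(\eps d_n)$ in $\|\cdot\|_2$, we obtain
\[
v=Z'(Z'|v)+(v|Z'')Z''-\tfrac12Z'(h'-h'')-\tfrac12(h'-h'')Z''=Z'\zeta-\zeta Z'',
\]
where $\zeta=\frac12\big((Z'|v)-(v|Z'')\big)\in\wM^\varphi$. Thus $\xi=1-\zeta$ satisfies
\[
\|Z'\xi-\xi Z''\|_2\leq K\eps d_n,\qquad\|\xi-1\|_\varphi\to0.
\]

It remains to replace $\xi$ by a unitary. The matrix $\hat\xi=\left(\begin{smallmatrix}0&\xi\\\xi^*&0\end{smallmatrix}\right)$ lies in the centralizer of $\mathrm{tr}\otimes\varphi$. So left and right multiplication by $\hat\xi$ are commuting self-adjoint operators on the GNS space. By the spectral theorem, the commutator of any element with $|\hat\xi|$ has GNS norm at most that of its commutator with $\hat\xi$. Applied to $\mathrm{diag}(Z_a',Z_a'')$, this gives $\|Z''|\xi|-|\xi|Z''\|_2\leq K\eps d_n$.

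By Eq.~\eqref{poincare}, $|\xi|$ is within $K\eps d_n$ of the scalar $\varphi(|\xi|)$, which tends to $1$. Write $\xi=w|\xi|$ with $w$ a unitary of the finite algebra $\wM^\varphi$. By Eq.~\eqref{rowcol}, $\|w^*Z'w-Z''\|_2\leq K\eps d_n$. Since $\gamma_n''^{-1}\circ\Ad w^*\circ\gamma_n'$ belongs to $\CG_{2s_n}$, we get $d(2s_n)\leq K\eps d_n$ for large $n$. This contradicts the choice of $s_n$ as soon as $K\eps\leq1/2$.
\end{proof}

Thm.~\ref{free} and Thm.~\ref{nonfree} together prove the theorem of the introduction. They also show that Shlyakhtenko's classification does not survive the deformation, even among representations of a fixed finite dimension.

\begin{Corollary}\label{cor}
For every sufficiently small $q\neq0$, there are two representations of the same finite dimension, whose eigenvalues generate the same group, such that the associated $q$-Araki-Woods factors are not isomorphic.
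\end{Corollary}

\begin{proof}
Fix $k\geq1$ with $2^{1-k}C\leq c/2$, and let $m=\lceil C/q^2\rceil$. The sum of $m$ rotation blocks with parameter $1/2$ has $T=m$. By Thm.~\ref{nonfree}, its factor is not an almost periodic free Araki-Woods factor. Now change the parameter of all but one block to $2^{-k}$. The eigenvalues still generate $2^{\mathbb Z}$, while $\|A\|=2^k$ and $q^2T\leq q^2+c/2$. For small $q$, Thm.~\ref{free} applies to this representation.
\end{proof}

\begin{Remark}
The following cases are not decided here.
\begin{enumerate}
\item The constants $c$ and $C$ do not match, so we obtain the order of the transition and not its exact location. The corresponding question for $|q|$ bounded away from $0$ is not treated.
\item Thm.~\ref{nonfree} holds for every $A$, but Thm.~\ref{free} requires $\|A\|^2\leq c/|q|$. For fixed $q$ it therefore does not cover arbitrarily small $\lambda$.
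\end{enumerate}
\end{Remark}

\begin{thebibliography}{BMRW23}

\bibitem[BMRW23]{BMRW} P.~Bikram, K.~Mukherjee, \'E.~Ricard and S.~Wang, \emph{On the factoriality of $q$-deformed Araki-Woods von Neumann algebras}, Comm. Math. Phys. \textbf{398} (2023).

\bibitem[Bo99]{B99} M.~Bo\.zejko, \emph{Ultracontractivity and strong Sobolev inequality for $q$-Ornstein-Uhlenbeck semigroup $(-1<q<1)$}, Infin. Dimens. Anal. Quantum Probab. Relat. Top. \textbf{2} (1999).

\bibitem[BKS97]{BKS} M.~Bo\.zejko, B.~K\"ummerer and R.~Speicher, \emph{$q$-Gaussian processes: non-commutative and classical aspects}, Comm. Math. Phys. \textbf{185} (1997).

\bibitem[BS91]{BS} M.~Bo\.zejko and R.~Speicher, \emph{An example of a generalized Brownian motion}, Comm. Math. Phys. \textbf{137} (1991).

\bibitem[Ca22]{Ca} M.~Caspers, \emph{On the isomorphism class of $q$-Gaussian $W^*$-algebras for infinite variables}, arXiv:2210.11128.

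\bibitem[Co74]{Co} A.~Connes, \emph{Almost periodic states and factors of type $\mathrm{III}_1$}, J. Funct. Anal. \textbf{16} (1974).

\bibitem[Da14]{Dab} Y.~Dabrowski, \emph{A free stochastic partial differential equation}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{50} (2014).

\bibitem[DT25]{DT} C.~Ding and H.~Tan, \emph{Structural and non-isomorphism results for $q$-Araki-Woods factors}, arXiv:2509.21636.

\bibitem[DY26]{DY} C.~Ding and Z.~Yang, \emph{Non-isomorphism of $q$-Gaussian von Neumann algebras in infinite variables}, arXiv:2609.07052.

\bibitem[EP03]{EP} E.~Effros and M.~Popa, \emph{Feynman diagrams and Wick products associated with $q$-Fock space}, Proc. Natl. Acad. Sci. USA \textbf{100} (2003).

\bibitem[GS14]{GS} A.~Guionnet and D.~Shlyakhtenko, \emph{Free monotone transport}, Invent. Math. \textbf{197} (2014).

\bibitem[He70]{Herz} C.~Herz, \emph{Sur le ph\'enom\`ene de Kunze-Stein}, C. R. Acad. Sci. Paris S\'er. A \textbf{271} (1970).

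\bibitem[Hi03]{Hiai} F.~Hiai, \emph{$q$-deformed Araki-Woods algebras}, in: Operator algebras and mathematical physics (Constan\c ta, 2001), Theta, Bucharest, 2003.

\bibitem[Is26]{Is} Y.~Isono, \emph{A boundary approach to rigidity of $q$-Araki-Woods factors}, arXiv:2610.27520.

\bibitem[KSW23]{KSW} M.~Kumar, A.~Skalski and M.~Wasilewski, \emph{Full solution of the factoriality question for $q$-Araki-Woods von Neumann algebras via conjugate variables}, arXiv:2301.08619.

\bibitem[MS22]{MS} A.~Miyagawa and R.~Speicher, \emph{A dual and conjugate system for $q$-Gaussians for all $q$}, arXiv:2203.00547.

\bibitem[Ne15]{Ne} B.~Nelson, \emph{Free monotone transport without a trace}, Comm. Math. Phys. \textbf{334} (2015).

\bibitem[No04]{Nou} A.~Nou, \emph{Non injectivity of the $q$-deformed von Neumann algebra}, Math. Ann. \textbf{330} (2004).

\bibitem[Po08]{Po} S.~Popa, \emph{On the superrigidity of malleable actions with spectral gap}, J. Amer. Math. Soc. \textbf{21} (2008).

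\bibitem[Sh97]{Sh97} D.~Shlyakhtenko, \emph{Free quasi-free states}, Pacific J. Math. \textbf{177} (1997).

\bibitem[Sh04]{Sh04} D.~Shlyakhtenko, \emph{Some estimates for non-microstates free entropy dimension with applications to $q$-semicircular families}, Int. Math. Res. Not. (2004), arXiv:math/0308093.

\end{thebibliography}

\end{document}
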